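\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\I{\mathbb I}
\def\L{\widetilde{\mathbb L}}
\def\F{\mathscr F}
\def\O{\mathscr O}
\def\M{\mathcal M}
\def\V{\mathcal V}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\t{\mathrm t}
\def\tr{\operatorname{tr}}
\def\eps{\varepsilon}
\def\1{\mathbf 1}

\begin{document}

\title[SDEs with half a derivative]{Stochastic differential equations with half a derivative: strong solutions and Brownian filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
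We determine how regular the matrix $a$ of a uniformly elliptic diffusion in $\R^d$ has to be for the diffusion to be a strong solution of an It\^o equation. For $d\ge2$ the existing theory works with one derivative. We show that the threshold is half a derivative. If $a$ is H\"older continuous of order greater than $1/2$, or satisfies a corresponding fractional Sobolev condition, we give an explicit square root of $a$ for which strong existence and pathwise uniqueness hold with every drift in the Krylov--R\"ockner class. If $a$ is H\"older continuous and has half a derivative in $L^2$, the filtration of the diffusion is generated by a $d$-dimensional Brownian motion. On the other hand, for each $d\ge2$ there is a scalar $a\in C^{1/2}$ whose diffusion cannot be realized in any Brownian filtration. For this $a$ no square root gives a strong solution, even if it is allowed to depend on the path.
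\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $a$ be a Borel function on $[0,1]\times\R^d$ with values in the positive definite matrices, and let $b$ be a Borel vector field. The diffusion with characteristics $(a,b)$ is usually built from the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\d X_t=b_t(X_t)\,\d t+\sigma_t(X_t)\,\d W_t,\qquad t\in[0,1],\quad X_0=x\in\R^d.
\end{equation}
Here $W$ is an $m$-dimensional Brownian motion and $\sigma$ is a \emph{square root} of $a$, that is, a Borel $d\times m$ matrix function with $\sigma\sigma^\t=a$. As in \cite{KR}, we require of every solution that $\int_0^1|b_t(X_t)|^2\d t<\infty$ almost surely.

For bounded $b$ and uniformly elliptic $a$, uniform continuity of $a$ is enough to determine the law of $X$ \cite{SV}. To obtain $X$ as a function of the noise, much more is assumed. Following Zvonkin \cite{Zv}, Veretennikov \cite{Ve} and Krylov--R\"ockner \cite{KR}, Zhang \cite{Zh} proved strong well-posedness, differentiability and stability when $\nabla\sigma$ and $b$ lie in $L^p_{t,x}$ with $p>d+2$. This was extended to $L^q_tL^p_x$ with $\frac dp+\frac2q<1$ in \cite{XXZZ}, and then to scaling-critical classes in \cite{Kr1,RZ,Kr2,BK}. Champagnat and Jabin \cite{CJ} reach $\nabla\sigma\in L^2$ for solutions with bounded densities. In dimension $d\ge2$, all these results ask for a full derivative of $\sigma$. For a prescribed $\sigma$ there is little room for improvement: Hess-Childs and Rowan \cite{HR} disprove pathwise uniqueness for drifts of any negative H\"older regularity, and Zvonkin's transformation turns such drifts into diffusion coefficients with H\"older exponent close to $1$. On the line the situation is different. There exponent $1/2$ suffices, by Yamada and Watanabe \cite{YW}, and no smaller exponent does, by Barlow \cite{Ba}.

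The diffusion itself, however, depends on $a$ and not on $\sigma$, while strong solvability can depend on the square root; see \cite{FIKP} for a planar example. We therefore ask for which $a$ \emph{some} square root makes \eqref{SDE} strongly solvable. We show that the answer is governed by the exponent $1/2$ in every dimension.

Our standing assumption is the following.
\begin{enumerate}[{\bf (H$^\alpha_K$)}]
\item There are $K\ge1$ and $\alpha\in(0,1)$ such that, for all $t,x,y$,
$$
K^{-1}\I\le a_t(x)\le K\I,\qquad \|a_t(x)-a_t(y)\|\le K|x-y|^\alpha .
$$
\end{enumerate}
The exponent $\alpha$ may be arbitrarily small. We write $\|\cdot\|$ for the Hilbert--Schmidt norm and $B_r(z)$ for a ball. For $p,q\in(1,\infty)$, the space $\L^q_p$ is defined by the norm
$$
\|f\|_{\L^q_p}:=\sup_{z\in\R^d}\Big(\int_0^1\|f_t\|_{L^p(B_1(z))}^q\,\d t\Big)^{1/q}.
$$
It contains $L^q([0,1];L^p(\R^d))$ and all bounded functions.

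\begin{theorem}\label{T1}
Let $d\ge2$ and assume {\bf (H$^\alpha_K$)}. Suppose that for some $s\in(\frac12,1]$ and some nonnegative $g\in\L^{q_0}_{p_0}$ with $\frac d{p_0}+\frac2{q_0}<2s-1$,
\begin{equation}\label{Hs}
\|a_t(x)-a_t(y)\|\le|x-y|^s\big(g_t(x)+g_t(y)\big),\qquad |x-y|\le1.
\end{equation}
Then $a$ has a square root $\sigma$ with $m=26d$ columns, H\"older continuous in $x$ uniformly in $t$, and independent of $t$ if $a$ is, with the following properties for all $p,q$ with $\frac dp+\frac2q<1$.
\begin{enumerate}[{\bf (A)}]
\item For every $b\in\L^q_p$ and every $x\in\R^d$, equation \eqref{SDE} has a strong solution $X^b(x)$, and pathwise uniqueness holds.
\item For $b,b'\in\L^q_p$, $x,y\in\R^d$ and $\vartheta\in(0,1)$,
$$
\E\sup_{t\le1}|X^b_t(x)-X^{b'}_t(y)|^\vartheta\le C\big(|x-y|+\|b-b'\|_{\L^q_p}\big)^\vartheta,
$$
where $C$ depends only on $\vartheta,p,q$, on $a$, and on a bound for the norms of $b$ and $b'$.
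\end{enumerate}
\end{theorem}

\begin{remark}
With $g$ constant, \eqref{Hs} says that $a\in C^s$ for some $s>\frac12$. With $s=1$, it follows from the Sobolev hypotheses of \cite{Zh,XXZZ}. The square root is
\begin{equation}\label{sigma}
\sigma_t(x)=\Big(\sqrt{a_t(x)-\delta\I}\,,\ \ \sqrt\delta\,\operatorname{diag}\big(\gamma(x_1)^\t,\dots,\gamma(x_d)^\t\big)\Big),\qquad\delta=\tfrac1{2K},
\end{equation}
where $\gamma$ is a snowflake curve on the unit sphere of $\R^{25}$ with exponent slightly above $\frac12$. So we make $\sigma$ deliberately rough. The second block is invisible in the law of one solution, but it dominates the relative motion of two nearby solutions and acts on each coordinate separately. That rough compressible noise can hold particles together is known from the isotropic flows of Le Jan and Raimond \cite{LJR}, where this happens only for $d\le3$. The product structure in \eqref{sigma} works in all dimensions.
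\end{remark}

If the square root may depend on the path, then $d$ Brownian motions are enough and the endpoint can be reached. We denote by $\F^X$ the usual augmentation of the natural filtration of a process $X$.

\begin{theorem}\label{T2}
Let $d\ge1$ and assume {\bf (H$^\alpha_K$)}. Suppose that for every $R>0$,
\begin{equation}\label{Hhalf}
\liminf_{r\downarrow0}\ \frac1{r^{d+1}}\int_0^1\!\!\int_{B_R}\!\int_{B_r}\|a_t(x+h)-a_t(x)\|^2\,\d h\,\d x\,\d t=0.
\end{equation}
Let $b$ be Borel and let $X$ be a weak solution of \eqref{SDE} for any square root of $a$. Then there is a $d$-dimensional Brownian motion $B$ with $\F^B=\F^X$, and
$$
\d X_t=b_t(X_t)\,\d t+\sqrt{a_t(X_t)}\,U_t^\t\,\d B_t
$$
for an $\F^X$-predictable process $U$ of orthogonal matrices.
\end{theorem}

Condition \eqref{Hhalf} holds if $a\in L^2([0,1];H^{1/2}_{\rm loc})$. Given {\bf (H$^\alpha_K$)}, it holds if $\nabla a\in L^1([0,1];L^1_{\rm loc})$. It also holds if $a$ has a modulus of continuity $\rho$ in $x$ with $\liminf_{r\downarrow0}\rho(r)/\sqrt r=0$.

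Both theorems fail for $a\in C^{1/2}$ when $d\ge2$. To state this, call $\rho:(0,\infty)\to(0,\infty)$ a \emph{regular modulus} if $\rho(r)/r^{\alpha_1}$ is nondecreasing and $\rho(r)/r^{\alpha_2}$ is nonincreasing for some $0<\alpha_1\le\alpha_2<1$. Define
\begin{equation}\label{theta}
\theta(x):=1+c_\rho\sum_{j=1}^d\sum_{k\ge0}\rho(2^{-k})\cos(2^kx_j),
\end{equation}
with $c_\rho>0$ so small that $\frac12\le\theta\le\frac32$. This function has modulus of continuity $C\rho$.

\begin{theorem}\label{T3}
Let $\rho$ be a regular modulus and let $a=\theta\I$. Assume one of the following:
\begin{enumerate}[(i)]
\item $d\ge2$ and $\liminf_{r\downarrow0}\rho(r)/\sqrt r>0$;
\item $d=1$ and $\int_0^1\rho(r)^{-2}\d r<\infty$.
\end{enumerate}
Let $B$ be a Brownian motion with finitely or countably many components, and let $x\in\R^d$. Then there is no $\F^B$-predictable matrix process $H$ such that
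\begin{equation}\label{real}
X_t=x+\int_0^tH_u\,\d B_u,\qquad H_tH_t^\t=a(X_t),\qquad t\in[0,1].
\end{equation}
In particular, for $b=0$, equation \eqref{SDE} has no strong solution for any square root of $a$, and the filtration of its weak solution is not generated by any Brownian motion.
\end{theorem}

For $\rho(r)=\sqrt r$ the matrix $a$ is in $C^{1/2}$, and so in $W^{s,p}_{\rm loc}$ for all $s<\frac12$ and all $p$. Thus half a derivative is the threshold in the Sobolev scale as well. Theorems \ref{T2} and \ref{T3}, together with the theorem of Yamada and Watanabe for $d=1$, give an exact criterion in terms of the modulus.

\begin{corollary}
Let $\rho$ be a regular modulus. All bounded, uniformly elliptic $a$ with modulus of continuity $O(\rho)$ give driftless diffusions with Brownian filtration if and only if
$$
\int_0^1\frac{\d r}{\rho(r)^2}=\infty\quad(d=1),\qquad\qquad\liminf_{r\downarrow0}\frac{\rho(r)}{\sqrt r}=0\quad(d\ge2).
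$$
\end{corollary}

\begin{remark}
Non-Brownian filtrations have been obtained from path-dependent changes of measure \cite{DFST} and of time \cite{ES}, and from Walsh's and sticky Brownian motions \cite{Ts,Wa}. We know of no earlier example generated by a uniformly elliptic diffusion in $\R^d$. The proof of Theorem \ref{T3} uses Tsirelson's method of correlated copies \cite{Ts}, and case (ii) strengthens Barlow's theorem. The proof of Theorem \ref{T2} uses the reflection coupling of Lindvall and Rogers \cite{LR}. The passage from couplings to a generating Brownian motion is in the spirit of Vershik's standardness theory; compare \cite{Em}. The exponent $1/2$ also appears in the comparison principles of Ishii and Lions \cite{IL} and in the generalized couplings of Kulik and Scheutzow \cite{KS}, which do not concern strong solutions. We leave open whether Theorem \ref{T1} holds with $m=d$, or under \eqref{Hhalf} alone.
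\end{remark}

Section 2 collects known estimates and constructs the curve $\gamma$. Section 3 studies the Lyapunov function behind Theorem \ref{T1}. The three theorems are proved in Sections 4, 5 and 6. The letters $C$ and $c$ stand for positive constants that may change from line to line.

\section{Preliminaries}

In this section $a$ satisfies {\bf (H$^\alpha_K$)}. The martingale problem for $(a,0)$ is well posed \cite[Theorem 7.2.1]{SV}, and we write $\P^0_x$ for its solution. By \cite[Theorem 1.2]{MPZ}, its transition density satisfies
\begin{equation}\label{gauss}
p(t,x;t',y)\le C(t'-t)^{-d/2}\e^{-c|x-y|^2/(t'-t)}.
\end{equation}

\begin{lemma}\label{Locc}
(i) For any Borel $b$, the law of any solution of \eqref{SDE} is absolutely continuous with respect to $\P^0_x$.

(ii) Let $d\ge2$ and $b\in\L^q_p$ with $\frac dp+\frac2q<1$. Then \eqref{SDE} has a weak solution. Every solution satisfies
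$$
\E\int_0^1|f_t(X_t)|\,\d t\le C\|f\|_{\L^q_p},\qquad\E\exp\Big(\int_0^1|h_t(X_t)|\,\d t\Big)\le C
$$
for $f\in\L^q_p$ and for $h\in\L^{q'}_{p'}$ with $\frac d{p'}+\frac2{q'}<2$. The constants do not depend on $x$, and depend on $b$ and $h$ only through bounds for their norms.
\end{lemma}

\begin{proof}
Stop $X$ when $\int_0^t|b_u(X_u)|^2\d u$ reaches $n$, and remove the drift by Girsanov's theorem. Uniqueness for the stopped martingale problem shows that, on the set of paths where this integral stays below $n$, the law of $X$ has density
$$
\mathcal E=\exp\Big(\int_0^1(a^{-1}b)_t(\omega_t)\cdot\d\omega_t-\frac12\int_0^1(b\cdot a^{-1}b)_t(\omega_t)\,\d t\Big)
$$
with respect to $\P^0_x$. Letting $n\to\infty$ gives (i).

By \eqref{gauss} and H\"older's inequality, the driftless diffusion started at time $t$ from any point satisfies
$$
\E\int_t^{t'}|h_u(X_u)|\,\d u\le C(t'-t)^{1-\frac d{2p'}-\frac1{q'}}\|h\|_{\L^{q'}_{p'}}.
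$$
By Khasminskii's lemma, $\int_0^1|h_t(X_t)|\d t$ has all exponential moments under $\P_x^0$. Taking $h=|b|^2$, we see that $\mathcal E$ is a probability density with all moments finite. This gives a weak solution, and both estimates follow from the Cauchy--Schwarz inequality.
\end{proof}

Let $\M f(x)$ be the supremum of the averages of $|f|$ over $B_r(x)$, $0<r\le2$. The operator $\M$ is bounded on $\L^q_p$. For continuous $\phi\in W^{1,1}_{\rm loc}$ we have the standard inequality
\begin{equation}\label{max}
|\phi(x)-\phi(y)|\le C|x-y|\big(\M|\nabla\phi|(x)+\M|\nabla\phi|(y)\big),\qquad|x-y|\le1.
\end{equation}

The next lemma is a case of \cite[Theorem 3.2]{XXZZ}, after time reversal.

\begin{lemma}\label{Lpde}
Let $b\in\L^q_p$ with $\frac dp+\frac2q<1$. There are $\nu,C>0$ such that, for all sufficiently large $\lambda$, the system
$$
\partial_tu+\tfrac12\tr(a\nabla^2u)+b\cdot\nabla u-\lambda u+b=0,\qquad u|_{t=1}=0,
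$$
has a bounded continuous solution $u^\lambda$ with $\partial_tu^\lambda\in\L^q_p$ and
$$
\|\nabla u^\lambda\|_\infty\le C\lambda^{-\nu},\qquad\|\nabla^2u^\lambda\|_{\L^q_p}\le C.
$$
\end{lemma}

Let $d\ge2$ and let $Y$ solve \eqref{SDE} with drift $b'\in\L^q_p$. By mollification and Lemma \ref{Locc}(ii), It\^o's formula applies to $u^\lambda_t(Y_t)$. It gives
\begin{equation}\label{ito}
\d\big(Y_t+u^\lambda_t(Y_t)\big)=\big[\lambda u^\lambda+(\I+\nabla u^\lambda)(b'-b)\big]_t(Y_t)\,\d t+\big[(\I+\nabla u^\lambda)\sigma\big]_t(Y_t)\,\d W_t.
\end{equation}

We finish with the snowflake curve. The construction is Assouad's \cite{As}.

\begin{lemma}\label{Lsnow}
For $\beta\in(\frac12,\frac23)$ there is $\gamma:\R\to\R^{25}$ with $|\gamma|\equiv1$ and
$$
c|h|^\beta\le|\gamma(v+h)-\gamma(v)|\le C|h|^\beta,\qquad v\in\R,\ |h|\le1.
$$
\end{lemma}

\begin{proof}
For $l=0,\dots,11$ let $\Gamma_l(v)$ be the sum of $2^{-k\beta}\e^{i2^kv}$ over $k\ge0$ with $k\equiv l\pmod{12}$. Then $\Gamma=(\Gamma_l)$ takes values in $\mathbb C^{12}=\R^{24}$ and $|\Gamma|<4$. Its increments are bounded by $\sum_k2^{-k\beta}\min(2,2^k|h|)\le C|h|^\beta$.

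Given $0<|h|\le1$, choose $k$ with $\frac12<2^k|h|\le1$. The increment of the $k$-th term has modulus at least $2\sin(\frac14)2^{-k\beta}>0.4\cdot2^{-k\beta}$. The other terms in the same residue class contribute at most
$$
2^{-k\beta}\sum_{j\ge1}\big(2\cdot2^{-12j\beta}+2^{-12j(1-\beta)}\big)\le\big(\tfrac2{63}+\tfrac1{15}\big)2^{-k\beta}<0.1\cdot2^{-k\beta}.
$$
Hence $|\Gamma(v+h)-\Gamma(v)|\ge0.3|h|^\beta$. Take $\gamma=\frac15\big(\Gamma,\sqrt{25-|\Gamma|^2}\big)$.
\end{proof}

\section{A study of the function $V$}

Fix numbers $\frac12<\beta<\mu<1$ and $0<\eps\le\min(\mu-\beta,\beta-\frac12)$. Put
$$
\kappa:=1+\eps,\qquad\eta:=\eps(\beta-\tfrac12),
$$
and define, for $z\in\R^d$,
\begin{equation}\label{V}
V(z):=\sum_{j=1}^d\big(z_j^2+|z|^{2\kappa}\big)^{1/2}-|z|^{1+\eta}.
\end{equation}
The sum is the $\ell^1$-norm with its corners rounded at the scale $|z|^\kappa\ll|z|$. The last term is concave, and it turns a lower bound on the noise into a negative drift.

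\begin{lemma}\label{LV}
Let $0<r:=|z|\le1$.

(i) We have $r-r^{1+\eta}\le V(z)\le Cr$ and $|\nabla^iV(z)|\le Cr^{-(i-1)\kappa}$ for $i=1,2,3$.

(ii) Let $F\ge0$, and let $\Sigma$ be a matrix with rows $\Sigma^1,\dots,\Sigma^d$ such that
\begin{equation}\label{rows}
\|\Sigma\|^2\ge C_0^{-1}r^{2\beta},\qquad|\Sigma^j|^2\le C_0\big(|z_j|^{2\beta}+r^{2\mu}+r^2F\big),\quad j=1,\dots,d.
\end{equation}
Then, with $C$ independent of $z$, $F$ and $\Sigma$,
\begin{equation}\label{Vdrift}
\tr\big(\Sigma^\t\nabla^2V(z)\Sigma\big)\le(-\eta+Cr^\eta)\,r^{\eta-1}\|\Sigma\|^2+Cr^{1-\eps}F.
\end{equation}
\end{lemma}

\begin{proof}
Write $w=|z|^\kappa$ and $N=(z_j^2+w^2)^{1/2}$. Thus $N$ is the Euclidean norm of the vector $(z_j,w)$, and $N\ge\max(|z_j|,w)$. The $i$-th derivatives of this norm are $O(N^{1-i})$, and $|\nabla^iw|\le Cr^{\kappa-i}$. The chain rule gives (i).

For (ii), direct differentiation gives
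\begin{align*}
\tr(\Sigma^\t\nabla^2N\Sigma)&=\frac wN\tr(\Sigma^\t\nabla^2w\,\Sigma)+\frac{|w\Sigma^j-z_j(\nabla w)^\t\Sigma|^2}{N^3}\\
&\le Cr^{\kappa-2}\|\Sigma\|^2+\frac{2w^2|\Sigma^j|^2}{N^3}.
\end{align*}
Here we used $z_j^2|\nabla w|^2/N^3\le|\nabla w|^2/w\le Cr^{\kappa-2}$. We also have $w^2|z_j|^{2\beta}/N^3\le w^{2\beta-1}$ and $w^2/N^3\le1/w$. So \eqref{rows} yields
$$
\frac{w^2|\Sigma^j|^2}{N^3}\le C_0\big(r^{\kappa(2\beta-1)}+r^{2\mu-\kappa}+r^{1-\eps}F\big).
$$
By the choice of $\eps$ and $\eta$,
$$
\kappa-2\ge2\eta-1,\qquad\kappa(2\beta-1)=2\beta-1+2\eta,\qquad2\mu-\kappa\ge2\beta-1+2\eta.
$$
Using the lower bound in \eqref{rows}, we obtain
$$
\tr(\Sigma^\t\nabla^2N\Sigma)\le Cr^{2\eta-1}\|\Sigma\|^2+Cr^{1-\eps}F.
$$
Sum over $j$ and use $\nabla^2|z|^{1+\eta}\ge\eta r^{\eta-1}\I$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We use twice the elementary inequality
\begin{equation}\label{young}
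r^{e_2}H\le r^{e_1}+r^{e_3}H^{(e_3-e_1)/(e_2-e_1)},\qquad r>0,\ H\ge0,\ e_1<e_2\le e_3.
\end{equation}
To check it, treat the cases $H\le r^{e_1-e_2}$ and $H>r^{e_1-e_2}$ separately.

\medskip\noindent{\bf (1)} \emph{The square root.} Choose $\mu\in(\frac12,s)$ so close to $\frac12$ that $\ell_0:=2(1-\mu)/(s-\mu)$ satisfies $\ell_0(\frac d{p_0}+\frac2{q_0})<2$. This is possible because $\ell_0\to2/(2s-1)$ as $\mu\downarrow\frac12$. Put $f:=g^{\ell_0}$. By \eqref{Hs} and \eqref{young} with $(e_1,e_2,e_3)=(2\mu,2s,2)$,
\begin{equation}\label{mixed}
\|a_t(x)-a_t(y)\|^2\le|x-y|^{2\mu}+C|x-y|^2\big(f_t(x)+f_t(y)\big),\qquad|x-y|\le1.
\end{equation}
Fix $\beta$ with $\frac12<\beta<\min(\mu,\frac23)$. Take $\gamma$ from Lemma \ref{Lsnow} and define $\sigma$ by \eqref{sigma}. Since $|\gamma|=1$, we have $\sigma\sigma^\t=a$. The matrix square root is Lipschitz on $\{A\ge\delta\I\}$, so $\sigma$ is H\"older continuous in $x$.

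Let $X$ and $Y$ be solutions on one filtered space with the same Brownian motion. Their drifts are $b$ and $b'$, and their starting points are $x$ and $y$. Set
$$
Z:=X-Y,\qquad r:=|Z|,\qquad\Sigma:=\sigma(X)-\sigma(Y),\qquad F:=f(X)+f(Y),
$$
where we omit the time variable. By \eqref{mixed} and Lemma \ref{Lsnow}, condition \eqref{rows} holds with $z=Z$ whenever $0<r\le1$.

\medskip\noindent{\bf (2)} \emph{A Zvonkin transformation for each scale.} Let $u_k:=u^\lambda$ with $\lambda=2^{k/2}$, as in Lemma \ref{Lpde}. Choose $\eps>0$ as in Section 3, and so small that $\eps\le\nu/6$ and
$$
\ell\,\ell_0\Big(\frac d{p_0}+\frac2{q_0}\Big)<2,\qquad\ell\Big(\frac dp+\frac2q\Big)<1,\qquad\text{where }\ell:=\frac{1+2\eps}{1-6\eps}.
$$
Note that $\eps<\frac16$. Fix $k_0\ge1$ such that, for $k\ge k_0$, the function $u_k$ is defined and
$$
\|\nabla u_k\|_\infty\le\min\big(\tfrac12,\,C2^{-3k\eps}\big).
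$$
Put
\begin{gather*}
Z^k:=Z+u_k(X)-u_k(Y),\qquad G_k:=\M|\nabla^2u_k|(X)+\M|\nabla^2u_k|(Y),\\
\Lambda:=F^\ell+\sum_{k\ge k_0}2^{-k\eps}G_k^{2\ell}.
\end{gather*}
The norms $\|\nabla^2u_k\|_{\L^q_p}$ are bounded uniformly in $k$. So Lemma \ref{Locc}(ii) and the choice of $\ell$ show that $\int_0^1\Lambda\,\d t$ has all exponential moments.

By \eqref{ito}, $\d Z^k=b^k\,\d t+\Sigma_k\,\d W$, where
\begin{align*}
|b^k|&\le2^{k/2}r+2|b-b'|(Y),\\
\Sigma_k&=\Sigma+\nabla u_k(X)\Sigma+\big(\nabla u_k(X)-\nabla u_k(Y)\big)\sigma(Y).
\end{align*}

Let $\chi$ be smooth and radially nonincreasing, equal to $1$ on $B_1$ and to $0$ outside $B_2$. With $V$ from \eqref{V}, set
$$
V_k(z):=\big(\chi(2^kz)-\chi(2^{k+1}z)\big)V(z).
$$
This function is smooth, nonnegative and supported in $\{2^{-k-1}\le|z|\le2^{-k+1}\}$. By Lemma \ref{LV}(i), $|\nabla^iV_k|\le C2^{k(i-1)\kappa}$ for $i=1,2,3$. Define
$$
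\V^n:=\sum_{k=k_0}^nV_k(Z^k),\qquad\V:=\sum_{k\ge k_0}V_k(Z^k).
$$

Since $|Z^k-Z|\le r/2$, the segment $[Z,Z^k]$ can meet the support of $V_k$ only if $2^{-k-2}\le r\le2^{-k+2}$. We call such an index $k$ \emph{active}. At any time there are at most five active indices. For each of them, if $r\le1$, we have by \eqref{max}
\begin{equation}\label{active}
|Z^k-Z|\le Cr^{1+3\eps},\qquad\|\Sigma_k-\Sigma\|\le Cr^{3\eps}\|\Sigma\|+CrG_k.
\end{equation}
Moreover $\sum_{k=k_0}^nV_k=V$ on $\{2^{-n}\le|z|\le2^{-k_0}\}$. Hence $|\V-V(Z)|\le Cr^{1+3\eps}$ for $r\le2^{-k_0}$. So there is $r_0\in(0,2^{-k_0})$ such that
\begin{equation}\label{comp}
r/2\le\V\le Cr,\qquad0\le\V-\V^n\le C2^{-n},\qquad\text{if }r\le r_0.
\end{equation}

\medskip\noindent{\bf (3)} \emph{The drift of $\V^n$.} By It\^o's formula this drift is
$$
D^n=\sum_{k=k_0}^n\Big(\nabla V_k(Z^k)\cdot b^k+\tfrac12\tr\big(\Sigma_k^\t\nabla^2V_k(Z^k)\Sigma_k\big)\Big).
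$$
It vanishes when $Z=0$. Let $0<r\le r_0$ and let $k$ be active. By \eqref{active},
\begin{align*}
|\nabla V_k(Z^k)\cdot b^k|&\le Cr^{1/2}+C|b-b'|(Y),\\
\|\nabla^2V_k(Z^k)-\nabla^2V_k(Z)\|&\le Cr^{-2\kappa}r^{1+3\eps}=Cr^{\eps-1},\\
\|\Sigma_k\Sigma_k^\t-\Sigma\Sigma^\t\|&\le r^{2\eps}\|\Sigma\|^2+2r^{-2\eps}\|\Sigma_k-\Sigma\|^2\le Cr^{2\eps}\|\Sigma\|^2+Cr^{2-2\eps}G_k^2.
\end{align*}
The last line is to be multiplied by $\|\nabla^2V_k\|\le Cr^{-1-\eps}$, which produces the term $r^{1-3\eps}G_k^2$. Inequality \eqref{young} with $(e_1,e_2,e_3)=(\frac12,1-3\eps,1+\eps)$ gives
\begin{equation}\label{absorb}
r^{1-3\eps}\big(F+G_k^2\big)\le2r^{1/2}+Cr\Lambda.
\end{equation}
Writing $V^n:=\sum_{k=k_0}^nV_k$, we conclude that
\begin{equation}\label{Dn}
D^n\le\tfrac12\tr\big(\Sigma^\t\nabla^2V^n(Z)\Sigma\big)+C\Big(r^{\eps-1}\|\Sigma\|^2+r^{1/2}+r\Lambda+|b-b'|(Y)\Big).
\end{equation}

Suppose first that $r>2^{-n}$. Then $V^n=V$ near $Z$, and we apply \eqref{Vdrift} and \eqref{absorb}. Since $\eps\ge2\eta$ and $2\beta-1+2\eta\le\frac12$, both $r^{\eps-1}\|\Sigma\|^2$ and $r^{1/2}$ are at most $Cr^{2\eta-1}\|\Sigma\|^2$. Thus
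$$
D^n\le\big(-\tfrac\eta2+Cr^\eta\big)r^{\eta-1}\|\Sigma\|^2+Cr\Lambda+C|b-b'|(Y).
$$
The first term is negative once $r_0$ is small enough, independently of $n$.

Suppose next that $r\le2^{-n}$. In \eqref{Dn} we now use $\|\nabla^2V^n(Z)\|\le Cr^{-\kappa}$ and $\|\Sigma\|^2\le C(r^{2\beta}+r^2F)$. Since $2\beta-\kappa\ge\eps$, inequality \eqref{absorb} gives
$$
D^n\le Cr^\eps+Cr\Lambda+C|b-b'|(Y).
$$
By \eqref{comp}, in both cases
\begin{equation}\label{Dfinal}
D^n\le C_1\Lambda\,(\V^n+2^{-n})+C2^{-n\eps}+C|b-b'|(Y).
\end{equation}

\medskip\noindent{\bf (4)} \emph{Conclusion.} Let $\Delta:=|x-y|+\|b-b'\|_{\L^q_p}$. By Lemma \ref{Locc}(ii), $\sup_t|Z_t-Z_0|$ has all moments. So we may assume that $\Delta<r_0$.

Put $A_t:=C_1\int_0^t\Lambda\,\d u$ and $\tau:=\inf\{t:|Z_t|\ge r_0\}$. Apply It\^o's formula to $\e^{-A}\V^n$, and use \eqref{Dfinal} together with $\int_0^1\e^{-A}\d A\le1$. For every stopping time $S\le\tau\wedge1$ we get
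$$
\E\,\e^{-A_S}\V^n_S\le C|x-y|+C2^{-n\eps}+C\,\E\int_0^1|b-b'|_t(Y_t)\,\d t.
$$
Let $n\to\infty$. By \eqref{comp} and Lemma \ref{Locc}(ii),
\begin{equation}\label{key}
\E\,\e^{-A_S}|Z_S|\le C\Delta.
\end{equation}
If $\Delta=0$, then $Z$ vanishes up to time $\tau\wedge1$, and hence on $[0,1]$. This is pathwise uniqueness. Weak existence is in Lemma \ref{Locc}(ii), so the Yamada--Watanabe principle gives {\bf (A)}.

In general, \eqref{key} shows that $\P(\sup_{t\le\tau\wedge1}\e^{-A_t}|Z_t|\ge\lambda)\le C\Delta/\lambda$ for all $\lambda>0$. Since $\e^{A_1}$ has all moments, H\"older's inequality gives
$$
\E\sup_{t\le\tau\wedge1}|Z_t|^{\vartheta'}\le C\Delta^{\vartheta'}\qquad\text{for every }\vartheta'\in(0,1).
$$
In particular $\P(\tau\le1)\le C\Delta^{\vartheta'}$. Take $\vartheta'>\vartheta$ and apply H\"older's inequality to $\E[\sup_t|Z_t|^\vartheta\1_{\{\tau\le1\}}]$. This proves {\bf (B)}.\qed

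\section{Proof of Theorem \ref{T2}}

In this section $\F:=\F^X$ and $\sigma:=\sqrt a$. After increasing $K$, we may assume that $\sigma$ also satisfies the two bounds in {\bf (H$^\alpha_K$)}. By L\'evy's theorem,
$$
W_t:=\int_0^t\sigma_u(X_u)^{-1}\big(\d X_u-b_u(X_u)\,\d u\big)
$$
is a $d$-dimensional $\F$-Brownian motion. Let $\O$ be the set of $\F$-predictable processes with values in the orthogonal group. It is a complete metric space for the norm of $L^2(\d t\otimes\P)$. For $U\in\O$, the process $W^U:=\int_0^\cdot U\,\d W$ is again an $\F$-Brownian motion.

\begin{proposition}\label{Papprox}
For every $\eps\in(0,1)$ there are $R\in\O$ and a continuous process $Y$, adapted to the filtration of $W^R$, such that with probability at least $1-\eps$,
$$
\sup_{t\le1}|X_t-Y_t|\le\eps\qquad\text{and}\qquad\int_0^1\1_{\{R_t\ne\I\}}\,\d t\le\eps.
$$
\end{proposition}

\begin{proof}
We use a large number $M$, a smooth compactly supported field $\tilde b$ with $|\tilde b|\le M$, and small numbers $t_0$ and $r\le1/(2M)$. They are chosen in this order in step (3). Let $L$ be the Lipschitz constant of $\tilde b$. Let $\tilde\sigma$ be the convolution of $\sigma$ in $x$ with a standard mollifier supported in $B_r$.

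\medskip\noindent{\bf (1)} \emph{The coupling.} We define $Y$ by
$$
\d Y_t=\tilde b_t(Y_t)\,\d t+\tilde\sigma_t(Y_t)R_t\,\d W_t,\qquad Y_0=x,\qquad Z:=X-Y,
$$
where $R$ alternates between two modes. We start with $R=\I$. When $|Z|$ reaches $2r$, we switch to the reflection
$$
R=\I-2vv^\t,\qquad v:=\tilde\sigma(Y)^{-1}Z\,/\,|\tilde\sigma(Y)^{-1}Z|.
$$
When $|Z|$ comes back to $r$, we return to $R=\I$, and so on.

In each mode the coefficients are bounded, and Lipschitz in $Y$ on the relevant region. So the equation has an $\F$-adapted solution. There are finitely many switches, because $Z$ is uniformly continuous. Since $\d Y=\tilde b(Y)\,\d t+\tilde\sigma(Y)\,\d W^R$ with Lipschitz coefficients, $Y$ is adapted to the filtration of $W^R$.

\medskip\noindent{\bf (2)} \emph{A Lyapunov function.} Let $\phi$ be smooth and nondecreasing, with $\phi=0$ on $[0,\frac12]$, $\phi=1$ on $[1,\infty)$ and $\phi'\le3$. Define $\psi$ by $\psi(0)=0$ and
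$$
\psi'(\varrho)=\phi(\varrho/r)\exp\Big(-\int_0^\varrho k(u)\,\d u\Big),\qquad k(u):=2K^2\big(3M+2K^2u^{2\alpha-1}\big).
$$
Then $0\le\psi'\le1$, and the Hessian of $\psi(|z|)$ is at most $(3/r)\I$. On $[r,1/M]$ we have $\psi''=-k\psi'$ and $\psi'\ge c_0$, where $c_0:=\exp(-6K^2-2K^4/\alpha)$ does not depend on $M$. We assume that $M\ge1/c_0$ and $2KM^{-\alpha}\le1/K$.

Let $D:=\sigma(X)-\tilde\sigma(Y)$. We estimate the drift of $\psi(|Z|)$ while $|Z|\le1/M$.

If $R=\I$, then $|Z|\le2r$, and by Jensen's inequality
$$
\|D\|^2\le C\omega_r(t,X),\qquad\omega_r(t,x):=r^{-d}\int_{B_{3r}}\|a_t(x+h)-a_t(x)\|^2\,\d h.
$$
So the drift is at most $|b-\tilde b|(X)+2Lr+C\omega_r(t,X)/r$.

If $R\ne\I$, then $|Z|\ge r$, and therefore $\|D\|\le2K|Z|^\alpha\le1/K$. The diffusion coefficient of $Z$ is
$$
\Gamma=D+\frac{2Zv^\t}{|\tilde\sigma(Y)^{-1}Z|}.
$$
With $e=Z/|Z|$ we have $|\Gamma^\t e|\ge2/K-\|D\|\ge1/K$ and $(\I-ee^\t)\Gamma=(\I-ee^\t)D$. So the drift is at most
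$$
|b-\tilde b|(X)+\psi'(|Z|)\Big(2M-\frac{k(|Z|)}{2K^2}+2K^2|Z|^{2\alpha-1}\Big)=|b-\tilde b|(X)-M\psi'(|Z|).
$$
Here $M\psi'(|Z|)\ge1$.

Let $\zeta:=\inf\{t:|Z_t|\ge1/M\}$. We have shown that, for $t_0\le t\le\zeta\wedge1$,
\begin{equation}\label{dom}
J_t:=\psi(|Z_t|)+\int_{t_0}^t\1_{\{R_u\ne\I\}}\,\d u\le A_t+N_t.
\end{equation}
Here $N$ is a local martingale with $N_{t_0}=0$, and
$$
A_t:=\sup_{u\le t_0}|Z_u|+\int_0^t|b-\tilde b|_u(X_u)\,\d u+2Lr+\frac Cr\int_{t_0}^t\omega_r(u,X_u)\,\d u.
$$

Put $\lambda:=c_0/(2M)$, so that $\psi(1/M)\ge\lambda$. Stop \eqref{dom} when $A$ exceeds $\eps\lambda/2$, and apply the maximal inequality to the nonnegative supermartingale $\eps\lambda/2+N$. Outside an event of probability $\eps/2+\P(A_1>\eps\lambda/2)$, we find that $\zeta>t_0$ and that $J<\lambda$ on $[t_0,\zeta\wedge1]$. This forces $\zeta>1$. It follows that $\sup_t|Z_t|\le1/M$ and $\int_0^1\1_{\{R\ne\I\}}\d t\le t_0+\lambda$.

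\medskip\noindent{\bf (3)} \emph{Choice of the parameters.} It remains to make $MA_1$ as small as we like in probability, with $t_0+1/M\le\eps$. First,
$$
M\int_0^1\big(|b|\1_{\{|b|>M\}}\big)_t(X_t)\,\d t\le\int_0^1\big(|b|^2\1_{\{|b|>M\}}\big)_t(X_t)\,\d t\to0\quad\text{a.s. as }M\to\infty.
$$
Fix a large $M$. Choose $\tilde b$ close to $b\1_{\{|b|\le M\}}$ in $L^1$ of the expected occupation measure of $(t,X_t)$. Next choose $t_0$ so that $M\sup_{u\le t_0}|Z_u|$ is small in probability. This can be done uniformly in $r$, because the coefficients of $Y$ are bounded uniformly in $r$.

Now choose a ball $B'$ that contains the path of $X$ with high probability. By \eqref{gauss} and \eqref{Hhalf},
$$
\frac1r\int_{t_0}^1\omega_r(u,X_u)\1_{B'}(X_u)\,\d u\to0
$$
in $L^1(\P^0_x)$ along a sequence $r\downarrow0$. By Lemma \ref{Locc}(i), the convergence also holds in probability for the given solution. Take $r$ from this sequence, small enough that $MLr$ is small too.
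\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We show that the set of $U\in\O$ for which $W^U$ generates $\F$ is a dense $G_\delta$. The theorem then follows with $B=W^U$.

Since $W^U$ is an $\F$-Brownian motion, its increments after time $t$ are independent of $\F_t$. Hence
\begin{equation}\label{imm}
\E[\xi\,|\,W^U]=\E\big[\xi\,\big|\,\F^{W^U}_t\big]\qquad\text{for }\xi\in L^2(\F_t).
\end{equation}
So $W^U$ generates the filtration $\F$ as soon as it generates $\F_1$. Let $(\xi_j)$ be a dense sequence in $L^2(\F_1)$, and put
$$
\Delta_j(U):=\big\|\xi_j-\E[\xi_j\,|\,W^U]\big\|_{L^2}=\inf_\Phi\|\xi_j-\Phi(W^U)\|_{L^2}.
$$
The infimum is over bounded continuous functions $\Phi$ on path space. The second expression shows that $\Delta_j$ is upper semicontinuous on $\O$. By Baire's theorem it suffices to prove that each open set $\{\Delta_j<1/i\}$ is dense.

Let $R^n$ and $Y^n$ be given by Proposition \ref{Papprox} with $\eps=1/n$, and let $W^n:=W^{R^n}$. Then $R^n\to\I$ in $\O$. For bounded continuous $\Phi$ we have $\Phi(Y^n)\to\Phi(X)$ in $L^2$, and $\Phi(Y^n)$ is $\sigma(W^n)$-measurable. By density,
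\begin{equation}\label{conv}
\E[\xi\,|\,W^n]\to\xi\ \text{ in }L^2\qquad\text{for every }\xi\in L^2(\F_1).
\end{equation}

Step processes $U=\sum_lu_l\1_{(t_l,t_{l+1}]}$ with orthogonal, $\F_{t_l}$-measurable $u_l$ are dense in $\O$. Fix one of them. Let $u_l^n$ be a measurably chosen orthogonal matrix nearest to $\E[u_l\,|\,W^n]$. By \eqref{imm} it is $\F^{W^n}_{t_l}$-measurable, and by \eqref{conv} it converges to $u_l$ in $L^2$. Hence
$$
U^n:=\sum_lu_l^nR^n\1_{(t_l,t_{l+1}]}\to U\quad\text{in }\O.
$$
On $(t_l,t_{l+1}]$ the increments of $W^{U^n}$ are those of $W^n$ multiplied by $u_l^n$. By induction on $l$, the two processes generate the same filtration. So \eqref{conv} gives $\Delta_j(U^n)\to0$, which proves the density.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We first show that $\theta$ attains its modulus near every point, at every scale and in every direction.

\begin{lemma}\label{Lrough}
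The function \eqref{theta} satisfies $|\theta(x)-\theta(y)|\le C\rho(|x-y|)$. Moreover, there are $M,c_1>0$ with the following property. For every $x\in\R^d$ and $0<|z|\le1$ there is $x'$ with
$$
|x'-x|\le M|z|,\qquad|\theta(x')-\theta(x'-z)|\ge c_1\rho(|z|).
$$
\end{lemma}

\begin{proof}
The upper bound follows from $\sum_k\rho(2^{-k})\min(2,2^kh)\le C\rho(h)$, which holds because $\rho$ is regular.

For the lower bound we may assume that $|z_1|=\max_j|z_j|$. Choose $k\ge0$ with $\frac12<2^k|z_1|\le1$, and put
$$
D(v):=\theta(x+2^{-k}ve_1)-\theta(x+2^{-k}ve_1-z),\qquad v\in\R.
$$
Let $\varphi$ be a Schwartz function such that $\int\e^{i\xi v}\varphi(v)\,\d v$ equals $1$ at $\xi=1$ and vanishes outside $(\frac12,2)$. Testing $D$ against $\varphi$ isolates one frequency:
$$
\Big|\int D\varphi\,\d v\Big|=\frac{c_\rho}2\,\rho(2^{-k})\,\big|1-\e^{-i2^kz_1}\big|\ge c\rho(|z|).
$$
Since $|D|\le C\rho(|z|)$, the region $|v|>M/2$ contributes at most half of the lower bound if $M$ is large. Hence $|D(v)|\ge c_1\rho(|z|)$ for some $|v|\le M/2$. Finally $2^{-k}\le2|z|$.
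\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that \eqref{real} holds. Then $X$ and $H$ are non-anticipating functionals of $B$. Let $B'$ be an independent copy of $B$, and for $\lambda\in(0,1)$ put $B^\lambda:=\lambda B+\sqrt{1-\lambda^2}B'$. Let $Y$ and $H'$ be the same functionals evaluated at $B^\lambda$. We work in the filtration of $(B,B')$ and write $\E_t$ for conditional expectation at time $t$. Set
$$
Z:=X-Y,\qquad\mathfrak m:=\E|Z_1|,\qquad S:=|\theta(X)-\theta(Y)|.
$$
Let $X_1=\sum_nI_n$ be the Wiener chaos expansion of $X_1$. Then $\E|Z_1|^2=2\sum_n(1-\lambda^n)\E|I_n|^2$, so $\mathfrak m\to0$ as $\lambda\uparrow1$. We obtain a contradiction by bounding $\mathfrak m$ from below, uniformly in $\lambda$.

\medskip\noindent{\bf (1)} \emph{Upper bounds in terms of $\mathfrak m$.} The process $Z$ is a martingale, with $\d\langle Z\rangle=Q\,\d t$ for a bounded matrix process $Q$. For a unit vector $\xi$ we have $|H^\t\xi|^2=\theta(X)$ and $|H'^\t\xi|^2=\theta(Y)$. Therefore
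\begin{equation}\label{Q}
\xi^\t Q\xi\ge\theta(X)+\theta(Y)-2\lambda\sqrt{\theta(X)\theta(Y)}\ge\tfrac16S^2+(1-\lambda).
\end{equation}
In particular, by the occupation times formula for the first coordinate, $Z_t\ne0$ for almost every $t$.

Apply It\^o's formula to $\Phi_r(z):=\sqrt{r^2+|z|^2}-r\le|z|$. The Hessian of $\Phi_r$ has the radial eigenvalue $r^2(r^2+|z|^2)^{-3/2}$, and its other $d-1$ eigenvalues equal $(r^2+|z|^2)^{-1/2}$. It follows that
\begin{equation}\label{E1}
\E\int_0^1\1_{\{|Z|\le4r\}}\tr Q\,\d t\le Cr\,\mathfrak m,\qquad r>0.
\end{equation}
If $d\ge2$, we also use \eqref{Q} in a transversal direction and let $r\downarrow0$. This gives
\begin{equation}\label{E2}
\E\int_0^1\frac{S^2}{|Z|}\,\d t\le12\,\mathfrak m.
\end{equation}

\medskip\noindent{\bf (2)} \emph{The time spent at one scale.} Let $r=2^{-k}$ with $k\ge1$, and let $t\le\frac12$. We work on the event $\Omega_t:=\{r\le|Z_t|<2r\}$. Apply Lemma \ref{Lrough} with $x=X_t$ and $z=Z_t$, choosing $x'$ measurably. Since $\rho(2\eps r)\le(2\eps)^{\alpha_1}\rho(r)$, there is a constant $\eps\in(0,\frac12)$ such that, for $u\ge t$,
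\begin{equation}\label{persist}
|X_u-x'|\le\eps r\ \text{ and }\ |Z_u-Z_t|\le\eps r\quad\Longrightarrow\quad S_u\ge\tfrac12c_1\rho(r).
\end{equation}

After time $t$, the process $X$ is a Brownian motion, independent of the past, run at a speed between $\frac12$ and $\frac32$. By scaling, with probability bounded below this Brownian motion lies in $B_{\eps r}(x')$ throughout the interval $[r^2/4,3r^2/2]$ of its own time. In that case $X_u\in B_{\eps r}(x')$ for all $u\in[t+r^2/2,t+r^2]$. Hence
\begin{equation}\label{visit}
\E_t\int_t^{t+r^2}\1_{\{|X_u-x'|\le\eps r\}}\,\d u\ge cr^2.
\end{equation}

Let $\tau:=\inf\{u\ge t:|Z_u-Z_t|\ge\eps r\}$, and let $\chi_r(u)$ be the indicator of $\{r/2\le|Z_u|\le4r\}$. Then $\chi_r=1$ on $[t,\tau]$. By \eqref{persist}, the part of \eqref{visit} before time $\tau$ is at most
$$
C\rho(r)^{-2}\,\E_t\int_t^{t+r^2}\chi_rS^2\,\d u.
$$
By Chebyshev's inequality, the part after time $\tau$ is at most
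$$
r^2\,\E_t\1_{\{\tau\le t+r^2\}}\le\eps^{-2}\,\E_t\int_t^{t+r^2}\chi_r\tr Q\,\d u.
$$
Multiply by $\1_{\Omega_t}$, take expectations, and integrate over $t\in[0,\frac12]$. Fubini's theorem and \eqref{E1} give
\begin{equation}\label{scale}
\E\int_0^{1/2}\1_{\{r\le|Z_t|<2r\}}\,\d t\le\frac C{\rho(r)^2}\,\E\int_0^1\chi_rS^2\,\d u+Cr\,\mathfrak m.
\end{equation}

\medskip\noindent{\bf (3)} \emph{Summation over the scales.} In case (i) we have $\chi_r/\rho(r)^2\le C\chi_r/|Z|$ and $\sum_k\chi_{2^{-k}}\le4$. So by \eqref{E2} the right sides of \eqref{scale} sum to at most $C\mathfrak m$.

In case (ii), \eqref{Q} and \eqref{E1} bound the first term in \eqref{scale} by $C\mathfrak m\,r/\rho(r)^2$. Since
$$
\sum_{k\ge1}\frac{2^{-k}}{\rho(2^{-k})^2}\le2\int_0^1\frac{\d r}{\rho(r)^2}<\infty,
$$
the sum is again at most $C\mathfrak m$.

Finally, $\P(|Z_t|\ge1)\le\mathfrak m$ because $|Z|$ is a submartingale, and $Z_t\ne0$ for almost every $t$. Therefore
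$$
\frac12=\E\int_0^{1/2}\1_{\{Z_t\ne0\}}\,\d t\le C\mathfrak m,
$$
with $C$ independent of $\lambda$. This contradicts $\mathfrak m\to0$.

A strong solution of \eqref{SDE} with $b=0$ would satisfy \eqref{real}. By the martingale representation theorem, so would a weak solution whose filtration is generated by a Brownian motion. This proves the last assertion.
\end{proof}

\end{document}
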